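\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\lam}{\lambda}
\newcommand{\ls}{\lambda_{\mathrm{spec}}}
\newcommand{\CP}{C_{\mathrm{P}}}
\newcommand{\CS}{C_{\mathrm{SI}}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\cod}{cod}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{question}{Question}

\begin{document}
\title{Uniqueness of Gibbs measures beyond the spectral threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
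The best known conditions for uniqueness of a repulsive Gibbs point process on $\R^d$ are the connective constant bound of Michelen and Perkins and the spectral threshold of G\"obel, Jenssen, Michelen, Pappik, Perkins and Schiller. We show that uniqueness persists strictly past the spectral threshold, by an explicit factor, for every exponentially decaying repulsive potential for which that threshold is finite. For hard spheres this improves the known range of uniqueness and analyticity in every dimension $d\ge2$. In high dimensions we improve the range by a factor exponential in $d$, from $(e/2+o(1))^{d/2}$ to $(1.3871\ldots-o(1))^{d/2}$ times the reciprocal of the excluded volume. The proof combines a heat flow inequality for non-negative functions with a self-improving Poincar\'e inequality.
\end{abstract}

\maketitle

\section{Introduction}

A repulsive pair potential is a symmetric measurable function $\phi:\R^d\times\R^d\to[0,\infty]$. We write
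\[
g(x,y)=1-e^{-\phi(x,y)},\qquad C_\phi=\sup_x\int g(x,y)\,dy,
\]
and assume that $0<C_\phi<\infty$. The letter $g$ also denotes the integral operator with this kernel. We say that $\phi$ \emph{decays exponentially} if $g(x,y)\le Ce^{-c|x-y|}$ for some $C,c>0$.

An \emph{activity} is a measure $m$ on $\R^d$ with bounded support and bounded density, and $m\le\lam$ means that the density is at most $\lam$. The Gibbs measure $\mu_m$ is the Poisson process of intensity $m$ reweighted by $e^{-H}$, where $H(X)=\sum_{\{x,y\}\subset X}\phi(x,y)$. Infinite-volume Gibbs measures at a constant activity $\lam$ are defined by the DLR equations, and at least one exists \cite{Jansen}. The basic problem is to decide for which $\lam$ there is only one.

The classical range is $\lam<1/(eC_\phi)$ \cite{Groeneveld,Penrose,Ruelle}, which Meeron \cite{Meeron} extended to $1/C_\phi$. Michelen and Perkins reached $e/C_\phi$ in \cite{MP1}. In \cite{MP2} they reached $e/\Delta_\phi$, where $\Delta_\phi\le C_\phi$ is their potential-weighted connective constant. More recently G\"obel, Jenssen, Michelen, Pappik, Perkins and Schiller \cite{GJ}, building on Kondratiev, Kuna and Ohlerich \cite{KKO}, proved uniqueness and analyticity for exponentially decaying potentials below the \emph{spectral threshold}
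\[
\ls=\Big(\sup_{\|u\|_2=1}-\ip{u}{gu}\Big)^{-1}\in[1/C_\phi,\infty].
\]
For hard spheres this is the best bound known in each dimension $d\ge2$, and it satisfies $C_\phi\ls=(e/2+o(1))^{d/2}$. Our purpose is to go past it.

\subsection{Spectral gaps and absence of phase transition}

The Dirichlet form of the birth--death dynamics for $\mu_m$ is
\[
\cE(f)=\E\sum_{x\in X}\big(f(X)-f(X-x)\big)^2,\qquad X\sim\mu_m .
\]
The \emph{uniform gap} $\gamma(\lam)$ is the largest number such that $\gamma(\lam)\Var f\le\cE(f)$ for all activities $m\le\lam$ and all bounded $f$. The bound behind \cite{GJ} is $\gamma(\lam)\ge1-\lam/\ls$. Our first result is that the gap never closes at $\ls$.

\begin{theorem}\label{thmGeneral}
Let $\phi$ be a repulsive potential with $\ls<\infty$. Put $z_0=C_\phi\ls$ and
\[
\lam_*=\Big(1+\frac{4}{(1+z_0)(7+3z_0)}\Big)\ls .
\]
If $\lam<\lam_*$, then $\gamma(\lam)\ge1-\max\{\lam,\ls\}/\lam_*>0$. If in addition $\phi$ decays exponentially, there is a unique Gibbs measure at activity $\lam$.
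\end{theorem}

For general potentials this complements the bound $e/\Delta_\phi$; we do not claim that $\lam_*$ is always the larger of the two.

\subsubsection{Example: the hard sphere model}
Here $g(x,y)=\one_{|x-y|<1}$, and $C_\phi$ is the volume of the unit ball. Theorem~\ref{thmGeneral} improves the known range in every dimension $d\ge2$, though only slightly. With the values of $z_0$ from \cite[Table 1]{GJ}, the bound on $\lam C_\phi$ rises from $7.559$ to $7.678$ for $d=2$, and from $11.604$ to $11.692$ for $d=3$. Our main result is an exponential improvement in high dimensions. Let
\[
\Theta=\frac2e\cdot\frac{2-\log2}{\log2}=1.3871\ldots,\qquad\text{while}\qquad \frac e2=1.3591\ldots .
\]

\begin{theorem}\label{thmSpheres}
Fix $1<b<\Theta$ and let $d$ be sufficiently large. If $\lam\le b^{d/2}/C_\phi$, then the hard sphere model on $\R^d$ satisfies $\gamma(\lam)\ge1/3$ and has a unique Gibbs measure at activity $\lam$.
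\end{theorem}

In particular uniqueness holds up to $1.01^d\ls$ for large $d$. Combining our gap estimates with the implications established in \cite{GJ} gives the following.

\begin{cor}\label{corAnalytic}
For a translation-invariant, exponentially decaying repulsive potential with $\ls<\infty$, the infinite-volume pressure is analytic on $[0,\lam_*)$. For hard spheres, with $b$ and $d$ as in Theorem~\ref{thmSpheres}, it is analytic on $[0,b^{d/2}/C_\phi)$.
\end{cor}

We have not found the optimal base in Theorem~\ref{thmSpheres}. Proposition~\ref{propLimit} shows that the bound on the gap is false for every $b>2$.

\subsection{A criterion for a uniform gap}

The spectral threshold compares the negative part of $g$ with the identity. Theorem~\ref{thmSpheres} rests on also allowing a small multiple of $\ip{|u|}{g|u|}$, a quantity that is not a quadratic form in $u$. Below $|n|$ is the total mass of a measure $n$, and $gn(x)=\int g(x,y)\,n(dy)$.

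\begin{theorem}\label{thmCriterion}
There is an absolute constant $c_0>0$ with the following property. Let $\phi$ be a repulsive potential, and let $\lam>0$ and $0<\eps\le c_0\log^{-4}(2+\lam C_\phi)$. Suppose that
\begin{align}
\ip{u}{gu}&\ge-\eps\ip{|u|}{g|u|}-\frac\eps\lam\|u\|_2^2&&\text{for all }u\in L^2(\R^d),\tag{A}\label{A}\\
\lam\int (gn)^2\,dx&\le\eps|n|^{3/2}&&\text{for all activities }n\le\lam.\tag{B}\label{B}
\end{align}
Then $\gamma(\lam)\ge1/3$.
\end{theorem}

\subsection{Methods}

The bound of \cite{KKO} comes from a Bochner identity (see also \cite{BCDP}) in which a non-negative second-order term is discarded. Theorem~\ref{thmGeneral} keeps that term. It also uses the spectral bound on $g$ at locations blocked by exactly one particle, and not only at unblocked ones.

Theorem~\ref{thmCriterion} is a continuity argument in the activity. We show that a Poincar\'e inequality with constant $4$ implies spectral independence with constant very close to $1$. This in turn gives back a Poincar\'e inequality with constant $3$. The second implication is the negative fields localization of Chen and Eldan \cite{CE}, developed for point processes by Kuchukova, Vempala and Zhang \cite{KVZ}; we prove the version we need. The first implication uses a local resampling identity in the spirit of Jenssen, Joos and Perkins \cite{JJP}.

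To verify \eqref{A} for hard spheres, we show that if $u$ has substantial Fourier mass where $\widehat g$ is negative, then $|u|$ has substantial mass at lower frequencies, where $\widehat g$ is positive and exponentially larger. This comes from a dimensional Bakry--\'Emery computation along a Schr\"odinger bridge, a technique we take from L\'eonard \cite{Leonard}, Conforti \cite{Conforti} and Ripani \cite{Ripani}.

The passage from a uniform gap to uniqueness is due to \cite{GJ}. We include a short proof in Section~\ref{secUnique}.

\section{The hard sphere kernel}\label{secKernel}

In this section $\nu=d/2$. For $0\le x<1$ let
\[
\Phi(x)=\int_0^x\frac{1+w^2}{1-w^2}\,dw=\log\frac{1+x}{1-x}-x .
\]
This function is increasing. With $\alpha=\log(e/2)=0.3068\ldots$ we have $\Phi(\alpha)=\log\Theta=0.3272\ldots$.

\subsection{Heat flow of a non-negative function}

Let $P_t=e^{t\Delta/2}$ be the heat semigroup.

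\begin{lemma}\label{lemHeat}
Let $a\ge0$ with $\|a\|_2=1$, and let $T>0$. Put $W=\ip{a}{P_Ta}$ and $c=\|\nabla P_{T/2}a\|_2^2/W$. Then $cT/d<1$ and
\[
W\le\exp\big(-\nu\,\Phi(cT/d)\big).
\]
\end{lemma}

\begin{proof}
Both $W>0$ and $c>0$ depend continuously on $a\in L^2$, and $\Phi(x)\to\infty$ as $x\to1$. We may therefore assume that $a$ is a finite positive combination of Gaussians with a common variance. Then the first derivatives of $\log P_ta$ grow at most linearly and the higher ones are bounded, which justifies the integrations by parts below.

For $0\le t\le T$ let $\chi_t=\log P_ta$ and $\psi_t=\log P_{T-t}a$. The probability density $q_t=e^{\chi_t+\psi_t}/W$ satisfies
\[
\frac{d}{dt}\int q_tF_t=\int q_t\Big(\partial_t+\tfrac12\Delta+\nabla\psi_t\cdot\nabla\Big)F_t .
\]
Since $\partial_t\psi=-\frac12(\Delta\psi+|\nabla\psi|^2)$, the operator in parentheses sends $\psi$ to $\frac12|\nabla\psi|^2$. It annihilates each $\partial_i\psi$, and so sends $|\nabla\psi|^2$ to $\|\nabla^2\psi\|_{\mathrm{HS}}^2$.

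Put $I(t)=\int q_t|\nabla\psi_t|^2$. Since $q_T=q_0=aP_Ta/W$, Jensen's inequality gives
\begin{equation}\label{eqAction}
\frac12\int_0^TI(t)\,dt=\int q_T\psi_T-\int q_0\psi_0=\int q_0\log\frac{a}{P_Ta}\le\log\frac1W .
\end{equation}
For every $t$ we have $\int q_t\nabla\chi_t\cdot\nabla\psi_t=c$ and $\int q_t|\nabla\chi_t|^2=I(T-t)$. Hence $I(T/2)=c$, and $I(t)I(T-t)\ge c^2$ by Cauchy--Schwarz. Integration by parts gives $\int q_t\Delta\psi_t=-(I(t)+c)$, so
\[
I'(t)=\int q_t\|\nabla^2\psi_t\|_{\mathrm{HS}}^2\ge\frac{(I(t)+c)^2}{d}.
\]
Let $0\le s\le T/2$ and $w=2cs/d$. Integrating the last inequality from $T/2$ shows that $w<1$ and $I(T/2+s)\ge c(1+w)/(1-w)$. The function $y\mapsto y+c^2/y$ increases for $y\ge c$, and therefore
\[
I(T/2+s)+I(T/2-s)\ge c\,\frac{1+w}{1-w}+c\,\frac{1-w}{1+w}=2c\,\frac{1+w^2}{1-w^2}.
\]
Integrating over $s$ shows that the left side of \eqref{eqAction} is at least $\nu\Phi(cT/d)$.
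\end{proof}

\subsection{Verifying the criterion}

\begin{prop}\label{propAB}
Fix $1<b<\Theta$. There is $c_b>0$ such that, for large $d$ and $0<\lam\le b^\nu/C_\phi$, the hard sphere potential satisfies \eqref{A} and \eqref{B} with $\eps=e^{-c_bd}$.
\end{prop}

\begin{proof}
We begin with \eqref{A}. Parametrize frequencies $k\in\R^d$ by $y=|k|^2/\nu^2$. The Fourier multiplier of $g$ is $C_\phi\Omega(y)$, where
\[
\Omega(y)=\Gamma(\nu+1)(2/|k|)^\nu J_\nu(|k|)=\prod_{i\ge1}\big(1-\nu^2y/j_{\nu,i}^2\big).
\]
Besides this product formula, we use the standard facts that $|J_\nu|\le1$, that the positive zeros $j_{\nu,i}$ exceed $\nu$, and that $\nu^{1/3}J_\nu(\nu)$ tends to a positive constant \cite[\S\S10.14, 10.19, 10.21]{DLMF}. By Stirling's formula, $\Omega(1)\ge e^{-\alpha\nu}$ for large $d$. The product formula shows that $\log\Omega$ is concave on $[0,1]$. Hence
\begin{equation}\label{eqLow}
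\Omega(y)\ge e^{-\alpha\nu y}\qquad(0\le y\le1).
\end{equation}
Stirling's formula also gives $|\Omega(y)|\le C\sqrt\nu\,e^{-\alpha\nu}y^{-\nu/2}$ for an absolute constant $C$. On $[1,2]$ we have $\frac12\log y\ge\frac{\log 2}{2}(y-1)\ge\alpha(y-1)$. Thus
\begin{equation}\label{eqHigh}
|\Omega(y)|\le C\sqrt\nu\,\big(e^{-\alpha\nu y}+e^{-2\alpha\nu}\big)\qquad(y\ge1).
\end{equation}

Choose $\tau\in(0,1/4)$ so small that $\beta=(1-\tau)\alpha$ satisfies $\Phi((1-2\tau)\beta)>\log b$. Put
\[
\delta=\exp\big(-\nu\Phi((1-2\tau)\beta)\big),\qquad T=2\beta/\nu .
\]
Then $P_T$ has multiplier $e^{-\beta\nu y}$. Also $e^{-2\alpha\nu}\le e^{-\tau\alpha\nu}\delta$, because $\Phi(\alpha)<7\alpha/4$.

Let $\|u\|_2=1$, $a=|u|$ and $W=\ip{a}{P_Ta}$. The heat kernel is positive, so $\ip{u}{P_Tu}\le W$. By \eqref{eqHigh}, the frequencies $y>1$ contribute at most
\begin{equation}\label{eqNeg}
2C\sqrt\nu\,e^{-\tau\alpha\nu}\max\{W,\delta\}\,C_\phi
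\end{equation}
in absolute value to each of $\ip{u}{gu}$ and $\ip{a}{ga}$. All other frequencies contribute non-negatively. If $W\le\delta$, then \eqref{A} follows, since $\delta b^\nu$ is exponentially small.

Suppose that $W>\delta$. Let $\sigma$ be the law of $y$ under the probability measure proportional to $e^{-\beta\nu y}|\widehat a(k)|^2dk$, and let $\bar y$ be its mean. In Lemma~\ref{lemHeat} we have $c=\nu^2\bar y$ and $cT/d=\beta\bar y$. The lemma therefore gives $\bar y<1-2\tau$, and Markov's inequality gives $\sigma([0,1-\tau])\ge\tau$. By \eqref{eqLow} and \eqref{eqNeg},
\[
\ip{a}{ga}\ge\big(\tau e^{-\tau(1-\tau)\alpha\nu}-2C\sqrt\nu\,e^{-\tau\alpha\nu}\big)WC_\phi\ge\frac\tau2e^{-\tau(1-\tau)\alpha\nu}WC_\phi
\]
for large $d$. Using \eqref{eqNeg} for $u$, we get
\[
\ip{u}{gu}\ge-\frac{4C\sqrt\nu}{\tau}\,e^{-\tau^2\alpha\nu}\ip{a}{ga}.
\]
This proves \eqref{A}.

For \eqref{B} we use the sharp Young inequality \cite{Beckner,BL} in the form
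\[
\|f*h\|_2\le(16/27)^{d/4}\|f\|_{4/3}\|h\|_{4/3}.
\]
Write $n=\lam h\,dx$ with $0\le h\le1$, so that $\|h\|_{4/3}^2\le(|n|/\lam)^{3/2}$. Taking $f$ to be the indicator of the unit ball gives
\[
\lam\int(gn)^2\,dx\le(16/27)^{\nu}(\lam C_\phi)^{3/2}|n|^{3/2}.
\]
Since $\frac{16}{27}\Theta^{3/2}<0.97$, this proves \eqref{B}.
\end{proof}

\subsection{An upper limit}

\begin{prop}\label{propLimit}
For hard spheres and fixed $b>2$, we have $\gamma(b^{\nu}/C_\phi)\to0$ as $d\to\infty$.
\end{prop}

\begin{proof}
Choose $a,s>0$ with $1/b<a^2<1/2$ and $2a^2+s^2<1<2a^2+2s^2$. Let $c_1,\dots,c_4$ be the vertices, in cyclic order, of a square of side $s$. Let $B_i$ be the set of points within distance $a$ of $c_i$ that are closer to $c_i$ than to the other vertices. Its volume is $(1-o(1))a^dC_\phi$. So for fixed $M$ and large $d$, the activity that spreads mass $M$ uniformly over each $B_i$ has density at most $b^\nu/C_\phi$.

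The squared distance between independent uniform points of $B_i$ and $B_j$ converges in probability to $2a^2+|c_i-c_j|^2$. By dominated convergence, the occupation numbers of the $B_i$ converge in law and in all moments to the hard-core model on the $4$-cycle at fugacity $M$. Let $f$ be the sign of $|X\cap(B_1\cup B_3)|-|X\cap(B_2\cup B_4)|$. Then $\cE(f)/\Var f\to4M/(4M+2M^2)$, and $M$ is arbitrary.
\end{proof}

\begin{question}
What is the supremum of those $b$ for which $\gamma(b^{d/2}/C_\phi)$ stays bounded away from zero as $d\to\infty$? By Theorem~\ref{thmSpheres} and Proposition~\ref{propLimit} it lies in $[\Theta,2]$.
\end{question}

\section{Gibbs measures and birth--death dynamics}\label{secPrelim}

From now on $\phi$ is any repulsive potential, $m\le\lam$ is an activity, and $z=\lam C_\phi$.

\subsection{Point process preliminaries}
Let $\pi_m=\sum_{k\ge0}m^{\otimes k}/k!$, viewed as a measure on finite configurations. Then $\mu_m=e^{-H}\pi_m/Z(m)$, where $Z(m)=\int e^{-H}d\pi_m$. Write $g_x=g(x,\cdot)$ and
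\[
r_x(X)=\prod_{y\in X}(1-g(x,y)),\qquad m_X(dx)=r_x(X)\,m(dx).
\]
Thus $m_{X+x}=(1-g_x)m_X$. The GNZ equation reads
\[
\E\sum_{x\in X}F(x,X-x)=\E\int F(x,X)\,m_X(dx).
\]
Let $p(x)=\E r_x>0$, so that $\rho=p\,m$ is the intensity measure of $X$. Reweighting $\mu_m$ by $r_x/p(x)$ gives the Gibbs measure with activity $(1-g_x)m$. A superscript $x$ will refer to that measure.

Let $\cP$ be the space of measurable functions bounded by a polynomial in $|X|$. For $f\in\cP$ put $D_xf(X)=f(X+x)-f(X)$ and
\[
Lf(X)=\int D_xf(X)\,m_X(dx)+\sum_{x\in X}\big(f(X-x)-f(X)\big).
\]
For functions $u(x,X)$ we use, from now on, the norm $\|u\|^2=\E\int u^2\,dm_X$ and its inner product. The GNZ equation gives $\E[f(-Lh)]=\ip{Df}{Dh}$ and $\cE(f)=\|Df\|^2$. By truncation, a Poincar\'e inequality for bounded functions extends to $\cP$.

The operator $L$ is essentially self-adjoint on $\cP$. Indeed, Cauchy--Schwarz and the GNZ equation give $\E(Lf+|X|f)^2\le C_m\E(1+|X|)f^2$, so the Kato--Rellich theorem applies. Its kernel consists of the constants, since $\cE(f)=0$ forces $f=f(\emptyset)$ almost surely.

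\subsection{The Bochner identity}
Define
\[
Au(x,X)=\int g(x,y)u(y,X)\,m_X(dy),\qquad
\cE_2(u)=\E\iint(1-g(x,y))\big(D_yu(x,\cdot)\big)^2\,dm_X\,dm_X .
\]
The next lemma is known \cite{BCDP,KKO}.

\begin{lemma}\label{lemBochner}
For $f\in\cP$ and $u=Df$ we have, pointwise,
\begin{equation}\label{eqCommute}
D_x(-Lf)=u(x,\cdot)+Au(x,\cdot)-L^xu(x,\cdot).
\end{equation}
If $\gamma>0$ and $\ip{u}{Au}+\cE_2(u)\ge-(1-\gamma)\|u\|^2$ for all such $u$, then $\gamma\Var f\le\cE(f)$ for all $f\in\cP$. In particular $\gamma(\lam)\ge1-z$.
\end{lemma}

\begin{proof}
Compare $Lf(X+x)$ with $Lf(X)$. The deaths of points of $X$, together with the births at rate $(1-g_x)m_X$, contribute $L^xu(x,\cdot)$ to the difference. The death of $x$ contributes $-u(x,\cdot)$. The births at rate $g_xm_X$ occur only from $X$, and contribute $-Au(x,\cdot)$. This is \eqref{eqCommute}.

Pairing \eqref{eqCommute} with $u$ gives $\E(Lf)^2=\|u\|^2+\ip{u}{Au}+\cE_2(u)$. Under the hypothesis, $\E(Lf)^2\ge\gamma\E[f(-Lf)]$ on a core, so $-L$ has no spectrum in $(0,\gamma)$. The last claim follows from $\|A\|\le z$.
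\end{proof}

\section{Past the spectral threshold}\label{secBochner}

\begin{proof}[Proof of the gap estimate in Theorem~\ref{thmGeneral}]
Since $\gamma(\lam)$ is non-increasing, we may assume $\theta:=\lam/\ls\ge1$. Put $\omega=\theta+z=\theta(1+z_0)$. On $L^2(m)$ the operator with kernel $g$ satisfies $-\theta\le g\le z$, and the same holds on $L^2(m_X)$. Fix $f\in\cP$, and put $u=Df$, $v=Au$ and $B=\theta+A$.

For functions $\psi(x,w,X)$ define
\[
\|\psi\|^2=\E\iint\psi^2\,g(x,w)\,m_X(dx)\,m_X(dw).
\]
We first show that $v^+(x,w,X):=v(x,X+w)$ satisfies
\begin{equation}\label{eqBlocked}
\|Bu\|^2+\|v^+\|^2\le\omega\ip{u}{Bu}.
\end{equation}
Map a pair of functions $h(x,X)$, $\psi(x,w,X)$ into $L^2(m\otimes\mu_m)$ by
\[
J(h,\psi)(x,X)=r_x(X)h(x,X)+\sum_{w\in X}g(x,w)\,r_x(X-w)\,\psi(x,w,X-w).
\]
The coefficients sum to at most $1$, since their sum is the probability that at most one of a family of independent events occurs. By Cauchy--Schwarz and the GNZ equation, $\|J(h,\psi)\|^2\le\|h\|^2+\|\psi\|^2$. Therefore $\widetilde B=\theta+J^*gJ$, with $g$ acting in the variable $x$, satisfies $0\le\widetilde B\le\omega$. Hence $\widetilde B^2\le\omega\widetilde B$. The GNZ equation gives $J^*U=(U(x,X),U(x,X+w))$, and we have $gJ(u,0)=v$. So $\widetilde B(u,0)=(Bu,v^+)$, which proves \eqref{eqBlocked}.

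Next, since $m_{X+w}=(1-g_w)m_X$,
\begin{equation}\label{eqShift}
v^+(x,w,X)=v(x,X)-\int g_xg_w\,u\,dm_X+\xi(x,w,X),\qquad \xi=\int g_x(1-g_w)\,D_wu\,dm_X .
\end{equation}
We claim that $\|\xi\|\le\frac\omega2\sqrt{\cE_2(u)}$. Fix $w$ and $X$, and put $n_1=g_wm_X$ and $n_2=(1-g_w)m_X$. For unit vectors $h_i\in L^2(n_i)$, the functions $U_\pm=g_wh_1\pm(1-g_w)h_2$ have squared norm at most $2$ in $L^2(m_X)$. Thus
\[
4\iint g(x,y)h_1(x)h_2(y)\,n_1(dx)\,n_2(dy)=\iint g\,U_+U_+\,dm_X^2-\iint g\,U_-U_-\,dm_X^2\le2z+2\theta .
\]
So $g$ has norm at most $\omega/2$ from $L^2(n_2)$ to $L^2(n_1)$. Integrating over $w$ and $X$ proves the claim.

Write $\partial u(x,w,X)=u(x,X)-u(w,X)$. Expanding the square gives
\begin{equation}\label{eqEdge}
-4\ip{u}{Au}\le\|\partial u\|^2\le2z\|u\|^2-2\ip{u}{Au}\le2\omega\|u\|^2 ,
\end{equation}
and the same holds with any function in place of $u$. The middle term on the right of \eqref{eqShift} is symmetric in $x$ and $w$. Antisymmetrizing \eqref{eqShift} therefore gives $\|\partial v\|\le2\|v^+\|+2\|\xi\|$. Since $\theta u=Bu-v$,
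\[
\theta\|\partial u\|\le\sqrt{2\omega}\,\|Bu\|+2\|v^+\|+\omega\sqrt{\cE_2(u)} .
\]
By Cauchy--Schwarz and \eqref{eqBlocked},
\[
\theta^2\|\partial u\|^2\le(3\omega+4)\big(\|Bu\|^2+\|v^+\|^2+\omega\cE_2(u)\big)\le\omega(3\omega+4)\big(\ip{u}{Bu}+\cE_2(u)\big).
\]
Put $\eta=4\theta^2/(\omega(3\omega+4))$. The lower bound in \eqref{eqEdge} now yields
\[
(1+\eta)\ip{u}{Au}+\cE_2(u)\ge-\theta\|u\|^2 .
\]
As $\cE_2\ge0$, Lemma~\ref{lemBochner} gives $\gamma(\lam)\ge1-\theta/(1+\eta)$. Finally, $\theta\ge1$ implies $\eta\ge4/((1+z_0)(7+3z_0))$.
\end{proof}

\section{A self-improving Poincar\'e inequality}\label{secBootstrap}

In this section we prove Theorem~\ref{thmCriterion}, and we assume \eqref{A} and \eqref{B} throughout. Put $\ell=\log(2+z)$ and $K=K_0\ell$. The absolute constant $K_0$ is chosen large first, and then $c_0$ is chosen small.

Fix a bounded region $\Lambda$, and write $S_h(X)=\sum_{x\in X}h(x)$. For $0<s\le\lam$, let $\CP(s)$ and $\CS(s)$ be the least constants such that
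\[
\Var f\le\CP(s)\,\cE(f),\qquad\Var S_h\le\CS(s)\int h^2\,d\rho
\]
for all bounded $f,h$ and all activities $m\le s$ supported in $\Lambda$. Both are non-decreasing in $s$. By Cauchy--Schwarz and the GNZ equation, $\E S_h^2\le\int h(x)^2\,\E^x(1+|X|)\,\rho(dx)$. This gives the crude bound
\begin{equation}\label{eqCrude}
\CS(s)\le1+\lam\operatorname{vol}(\Lambda).
\end{equation}

\subsection{Localization}
The following is a form of the localization argument of \cite{CE,KVZ}.

\begin{lemma}\label{lemLocal}
For $0<t<1$ and $0<s\le\lam$ we have $\CP(s)\le t^{1-\CS(s)}\,\CP(ts)$.
\end{lemma}

\begin{proof}
Let $m\le s$ and let $f$ be bounded. Place each point of $X\sim\mu_m$ in $U$ with probability $t$ and in $Y$ otherwise, independently. Given $Y$, the law of $U$ is $\mu_{tm_Y}$. Hence $V(t):=\E\Var(f(X)\mid Y)$ satisfies
\[
V(t)\le\CP(ts)\,\E\sum_{x\in U}\big(f(X)-f(X-x)\big)^2=t\,\CP(ts)\,\cE(f),
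\]
and $V(1)=\Var f$. It remains to show that $tV'(t)\le\CS(s)V(t)$.

Put $N_f(Y)=\int t^{|U|}(fe^{-H})(Y+U)\,\pi_m(dU)$, and let $M=N_f/N_1$, with $0/0=0$. Then $M(Y)=\E[f(X)\mid Y]$, and $Y$ has law $(1-t)^{|Y|}N_1\pi_m/Z(m)$. Given $Y$, the intensity of $U$ is
\[
\rho_Y(dx)=t\,\frac{N_1(Y+x)}{N_1(Y)}\,m(dx).
\]
We have $\partial_tN_f(Y)=\int N_f(Y+x)\,m(dx)$, and likewise for $N_1$. Differentiate
\[
\E M^2=Z(m)^{-1}\int(1-t)^{|Y|}\,\frac{N_f^2}{N_1}\,d\pi_m
\]
in $t$, applying the Mecke formula for $\pi_m$ to the term containing the factor $|Y|$. The three resulting terms form a square:
\[
-\frac{d}{dt}\E M^2=\E\int\big(M(Y+x)^2-2M(Y)M(Y+x)+M(Y)^2\big)\frac{N_1(Y+x)}{N_1(Y)}\,m(dx).
\]
That is, $tV'(t)=\E\int(D_xM)^2\,\rho_Y(dx)$. The Mecke formula also gives
\[
\Cov(f(X),S_h(U)\mid Y)=\int h(x)\,D_xM\,\rho_Y(dx).
\]
Taking $h(x)=D_xM$ and applying Cauchy--Schwarz yields $\int(D_xM)^2\,d\rho_Y\le\CS(s)\Var(f(X)\mid Y)$, as required.
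\end{proof}

\subsection{Degrees and codegrees}
For a configuration $X$ define
\[
\deg(x)=\int g_x\,dm_X,\qquad\cod(x,y)=\int g_xg_y\,dm_X .
\]
Degrees can be as large as $z$. The next lemma shows that on average they act as if they were $O(\log z)$.

\begin{lemma}\label{lemDegrees}
For every activity $m\le\lam$ and every $h\in L^2(\rho)$,
\begin{align*}
\E\iint g(x,y)\,|h(x)h(y)|\,dm_X\,dm_X&\le\big(2K+3ze^{-K/2}\big)\int h^2d\rho,\\
\E\iint\cod(x,y)^2\,|h(x)h(y)|\,dm_X\,dm_X&\le\big(\eps(2K)^{3/2}+3z^3e^{-K/2}\big)\int h^2d\rho .
\end{align*}
\end{lemma}

\begin{proof}
Call $x,y$ \emph{twins} in $X$ if $\deg(x)-\cod(x,y)$ and $\deg(y)-\cod(x,y)$ are both at most $K$. We treat twins and other pairs separately.

\emph{Pairs that are not twins.} If $n\le\lam$ and $|n|=K$, then Cauchy--Schwarz and \eqref{B} give $\int gn\,dn\le\eps^{1/2}K^{5/4}\le1$. Since $e^{-H(X)}\ge1-\sum_{\{x,y\}\subset X}g(x,y)$, it follows that
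\[
Z(n)\ge e^K\Big(1-\frac12\int gn\,dn\Big)\ge\frac{e^K}{2}.
\]
By monotonicity, $Z(n)\ge e^K/2$ whenever $n\le\lam$ and $|n|\ge K$.

Split $m=(1-g_x)m+g_xm$ in the definition of $Z(m)$, and integrate first over the points coming from $g_xm$. As $\pi_{(1-g_x)m}=r_x\pi_m$, this gives the identity
\[
\E\big[r_x(X)\,Z(g_xm_X)\big]=1.
\]
Since $|g_xm_X|=\deg(x)$, we obtain $\E[r_x\one_{\deg(x)>K}]\le2e^{-K}$. Apply this to the activity $(1-g_y)m$, for which the degree of $x$ is $\deg(x)-\cod(x,y)$. We get
\[
\E\big[r_xr_y\one_{\deg(x)-\cod(x,y)>K}\big]\le2e^{-K}p(y).
\]
The left side is also at most $p(x)$. Taking the geometric mean of the two bounds, and then exchanging the roles of $x$ and $y$, gives
\[
\E\big[r_xr_y\one_{x,y\text{ not twins}}\big]\le3e^{-K/2}\sqrt{p(x)p(y)} .
\]
Moreover $\cod(x,y)^2\le z\int g_xg_y\,dm$, and the integral of this bound against $m(dy)$ is at most $z^3$. Schur's test on $L^2(m)$, applied to $|h|\sqrt p$, shows that these pairs contribute at most the second term in each of the two bounds.

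\emph{Twins.} Fix $X$ and $x$. Let $n=g_xm_X$, so that $|n|=\deg(x)$ and $\cod(x,y)=gn(y)$. Let $n'$ be the restriction of $m_X$ to the twins of $x$. Being twins is a symmetric relation and $2|h(x)h(y)|\le h(x)^2+h(y)^2$, so it suffices to prove that
\begin{equation}\label{eqTwins}
\int g_x\,dn'\le2K,\qquad\int(gn)^2\,dn'\le\eps(2K)^{3/2}.
\end{equation}
If $|n|\le2K$, the first bound is immediate and the second is \eqref{B}. If $|n|>2K$, every twin $y$ of $x$ has $|n|/2\le gn(y)\le|n|$. Applying \eqref{B} to $n'$ gives
\[
\tfrac12|n|\,|n'|\le\int gn\,dn'=\int gn'\,dn\le|n|^{1/2}\eps^{1/2}|n'|^{3/4}.
\]
Thus $|n|^2|n'|\le16\eps^2$, which implies both bounds in \eqref{eqTwins}.
\end{proof}

\subsection{Closing the argument}

\begin{lemma}\label{lemImprove}
If $0<s\le\lam$ and $\CP(s)\le4$, then $\CS(s)\le1+1/(10\ell)$.
\end{lemma}

\begin{proof}
Let $m\le s$ be supported in $\Lambda$, and put
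\[
\eps_1=\eps\big(1+2K+3ze^{-K/2}\big),\qquad\eps_2=\eps(2K)^{3/2}+3z^3e^{-K/2}.
\]
We regard $h(x)$ as a function of $(x,X)$, so that $\|h\|$ is its norm in $L^2(\rho)$. Define
\[
\bar Ah(x)=\E^x[Ah(x,X)].
\]
Then $\ip{h'}{\bar Ah}=\ip{h'}{Ah}$, so $\bar A$ is a bounded self-adjoint operator on $L^2(\rho)$. It preserves bounded functions. Apply \eqref{A} to $h$ times the density of $m_X$, take expectations, and use Lemma~\ref{lemDegrees}. This gives $\bar A\ge-\eps_1$.

For bounded $h$ put $f=h+\bar Ah$ and $R=-LS_h-S_f$. Then $\|h\|\le\|f\|/(1-\eps_1)$. Since $-LS_h=S_h-\int h\,dm_X$, we have
\[
D_xR=Ah(x,X)-\bar Ah(x),\qquad\text{and so}\qquad\cE(R)=\int\Var^x\big(Ah(x,\cdot)\big)\,\rho(dx).
\]
Apply the Poincar\'e inequality for the activity $(1-g_x)m$, noting that $D_wAh(x,\cdot)=-\int g_xg_wh\,dm_X$. By Lemma~\ref{lemDegrees},
\begin{align*}
\cE(R)&\le4\,\E\iint\Big(\int g_xg_wh\,dm_X\Big)^2m_X(dx)\,m_X(dw)\\
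&=4\,\E\iint\cod(y,y')^2h(y)h(y')\,m_X(dy)\,m_X(dy')\le4\eps_2\|h\|^2 .
\end{align*}
The Poincar\'e inequality for $m$ now gives $\Var R\le16\eps_2\|h\|^2$ and $\Var S_f\le4\|f\|^2$. Since $\Cov(S_f,-LS_h)=\ip{f}{h}$,
\[
\Var S_f=\ip{f}{h}-\Cov(S_f,R)\le\frac{1+8\sqrt{\eps_2}}{1-\eps_1}\,\|f\|^2 .
\]
The operator $1+\bar A$ is invertible, so such $f$ are dense in $L^2(\rho)$. By \eqref{eqCrude} the bound extends to all $f$.

Finally, $z^3e^{-K/2}\le(2+z)^{3-K_0/2}$ and $\eps\le c_0\ell^{-4}$. Choosing $K_0$ large and then $c_0$ small makes $\ell\eps_1$ and $\ell^2\eps_2$ as small as we wish, uniformly in $z$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmCriterion}]
Let $s_0=1/(2C_\phi)$. By Lemma~\ref{lemBochner} we may assume $\lam>s_0$, and we have $\CP(s_0)\le2$. Lemma~\ref{lemLocal} and \eqref{eqCrude} show that the non-decreasing function $\CP$ is finite and continuous on $[s_0,\lam]$. Whenever $\CP(s)\le4$, Lemmas~\ref{lemLocal} and~\ref{lemImprove} give
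\[
\CP(s)\le2(2z)^{1/(10\ell)}\le2e^{1/5}<3 .
\]
So $\CP$ takes no value in $[3,4]$, and continuity forces $\CP(\lam)<3$. The region $\Lambda$ was arbitrary.
\end{proof}

\section{Uniqueness and analyticity of the pressure}\label{secUnique}

\begin{prop}[cf.\ \cite{GJ}]\label{propUnique}
If $\phi$ decays exponentially and $\gamma(\lam)>0$, then there is a unique Gibbs measure at activity $\lam$.
\end{prop}

\begin{proof}
Let $g(x,y)\le Ce^{-2\kappa|x-y|}$, and fix a bounded function $f$ that depends only on the points in a bounded set. Constants below may depend on $f$, $\phi$ and $\lam$, but not on the activity $m\le\lam$. Put
\[
s=2\lam\sup_x\int g(x,y)e^{\kappa|x-y|}\,dy,\qquad Q=s(s-L)^{-1}.
\]
The operator $L$ generates a non-explosive jump process. So for bounded $h$, the function $F=Qh$ is bounded and solves $(s-L)F=sh$ pointwise. By \eqref{eqCommute},
\[
(s+1-L^y)D_yF=sD_yh-(ADF)(y,\cdot).
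\]
Let $[h]_x$ be the supremum of $e^{\kappa|x-y|}|D_yh(X)|$ over all $X$ and all $y$ in the support of $m$. The maximum principle for $L^y$ gives $(s+1)[F]_x\le s[h]_x+\frac s2[F]_x$. Hence $[Qh]_x\le2[h]_x$.

Since $|D_yr_x|\le g(x,y)$, we have $[r_x]_x\le C$ and $\cE(r_x)\le z$. Using the spectral gap for the first bound and the previous paragraph for the second, we get
\[
|\ip{Df}{DQ^nr_x}|\le C\min\big\{(1+\gamma(\lam)/s)^{-n},\;2^ne^{-\kappa|x|}\big\}.
\]
Because $1-Q=-LQ/s$, it follows that
\[
|\Cov(f,r_x)|=\frac1s\Big|\sum_{n\ge1}\ip{Df}{DQ^nr_x}\Big|\le Ce^{-c|x|}.
\]
Along the line segment between two activities $m,m'\le\lam$, the derivative of $\E f$ is
\[
\int\big(\Cov(f,r_x)+\E[r_xD_xf]\big)\,(m'-m)(dx).
\]
The second term in the integrand is bounded and vanishes for large $|x|$. Therefore
\begin{equation}\label{eqStable}
|\E_{\mu_{m'}}f-\E_{\mu_m}f|\le C\int e^{-c|x|}\,|m'-m|(dx).
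\end{equation}

Now let $X$ be a sample from an infinite-volume Gibbs measure. Let $\Lambda$ be a large ball centered at the origin, and let $m=\lam\one_\Lambda\,dx$. Given $X\setminus\Lambda$, the law of $X\cap\Lambda$ is $\mu_{m'}$ with $m'=m_{X\setminus\Lambda}$. The intensity of $X$ is at most $\lam$, so $\E[1-r_x(X\setminus\Lambda)]\le\lam\int_{\Lambda^c}g(x,y)\,dy$. By \eqref{eqStable},
\[
|\E f(X)-\E_{\mu_m}f|\le C\int e^{-c|x|}\int_{\Lambda^c}g(x,y)\,dy\,dx .
\]
The right side tends to $0$ as $\Lambda\uparrow\R^d$. So all Gibbs measures give $f$ the same expectation, and hence they coincide.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thmGeneral} and~\ref{thmSpheres}]
The gap estimate in Theorem~\ref{thmGeneral} was proved in Section~\ref{secBochner}. In the setting of Theorem~\ref{thmSpheres} we have $\log(2+\lam C_\phi)=O(d)$. So for large $d$, Proposition~\ref{propAB} supplies the hypotheses of Theorem~\ref{thmCriterion}, and $\gamma(\lam)\ge1/3$. In both cases uniqueness follows from Proposition~\ref{propUnique}.
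\end{proof}

\begin{proof}[Proof of Corollary~\ref{corAnalytic}]
We use the following result of \cite{GJ} (see the chain of implications in Figure~1 there). For an exponentially decaying repulsive potential, a spectral gap that is uniform over all activities $m\le\lam$ implies single-site strong spatial mixing, then zero-freeness of the partition function, and then analyticity of the pressure on $[0,\lam)$. Theorems~\ref{thmGeneral} and~\ref{thmSpheres} provide such a gap in the stated ranges.
\end{proof}

\end{document}
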